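# Stable vortex rings at every flux, and uniqueness of vortex dipoles at every impulse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every steady vortex ring or planar vortex pair of Morse index one is orbitally stable, for a general monotone vorticity function and with a quantitative estimate. Least-action solutions exist and have index one for all positive speeds and fluxes. In particular, Norbury's problem has an orbitally stable solution at every flux; this was known only near Hill's vortex and for thin rings. We also prove uniqueness of the least-action pair for convex power vorticity functions. This settles the uniqueness and stability of the Abe–Choi dipoles in the intermediate range left open by Abe, Jeong, Qin and Zhan.

## 1. Introduction

### Setting

Let $\alpha\in\{0,1\}$ and $\Pi=\{x=(r,z):r>0\}$, and put
$$d\nu=r^\alpha\,dr\,dz,\qquad w=\frac{r^{1+\alpha}}{1+\alpha},\qquad L=-r^{-\alpha}\operatorname{div}(r^{-\alpha}\nabla).$$
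Let $\mathcal H$ be the completion of $C_c^\infty(\Pi)$ for the norm $\|\varphi\|^2=\int r^{-\alpha}|\nabla\varphi|^2dx$. For a measure $\sigma$ of finite energy, define $G\sigma\in\mathcal H$ by $\langle G\sigma,\varphi\rangle=\int\varphi\,d\sigma$. We write $G\zeta=G(\zeta\nu)=L^{-1}\zeta$. The lake equation with depth $r^\alpha$ is
$$\partial_t\zeta+u\cdot\nabla\zeta=0,\qquad u=r^{-\alpha}(-\partial_z,\partial_r)G\zeta. \tag{1}$$
For $\alpha=1$ this is the three-dimensional axisymmetric Euler equation without swirl, with $\zeta=\omega^\theta/r$. For $\alpha=0$ it is the planar Euler equation for vorticity odd in $r$.

Energy, impulse and circulation are
$$E(\zeta)=\tfrac12\|G\zeta\|^2,\qquad I(\zeta)=\int w\zeta\,d\nu,\qquad M(\zeta)=\int\zeta\,d\nu .$$
Let $\|\zeta\|_X=\int(1+w)|\zeta|\,d\nu+\|\zeta\|_{L^2(\nu)}$. A solution $\zeta(t)\ge0$ of (1) is *admissible* if it is continuous in $X$, conserves $E$ and $I$, and remains a $\nu$-rearrangement of $\zeta(0)$. The Yudovich solution with bounded, compactly supported, nonnegative data is admissible; see [C, Lemma 3.4] and [AC] for more general data.

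Throughout, the *vorticity function* $f$ vanishes on $(-\infty,0]$. On $(0,\infty)$ it is positive, nondecreasing, and the restriction of a function in $C^1[0,\infty)$. A jump $\lambda=f(0+)\ge0$ is allowed. Put $F(t)=\int_0^tf$.

A *steady vortex* of speed $W>0$ and flux $\gamma>0$ is a nonzero bounded function $\xi$, compactly supported in $\Pi$, such that
$$\xi=f(\Psi),\qquad \Psi=\psi-Ww-\gamma,\qquad\psi=G\xi .$$
Then $\xi(r,z-Wt)$ solves (1). We write $\xi_\tau=\xi(r,z-\tau)$. *Norbury's problem* is the case $\alpha=1$, $f=\lambda\mathbf 1_{(0,\infty)}$.

The action is
$$S(\varphi)=\tfrac12\|\varphi\|^2-\int F(\varphi-Ww-\gamma)\,d\nu .$$
A *ground state* is a steady vortex with the least $S(\psi)$ for the given $f,W,\gamma$. Since $S$ need not be $C^2$, we define
$$Q(H)=\limsup_{t\to0}\,2t^{-2}\big(S(\psi+tH)-S(\psi)\big),\qquad H\in \mathrm{Lip}_c(\Pi).$$
The *Morse index* is the supremum of the dimensions of the subspaces on which $Q<0$ away from $0$.

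### Previous results

**Rings.** Existence is classical [FB, Ni, FT, AS]. Norbury [No] computed a family joining Hill's vortex ($\gamma=0$) to thin rings. Amick and Turner [AT] constructed a global continuum of solutions. Qin and Zhan [QZ] proved that it reaches every flux, and that the centred solution is unique for small and for large flux.

Orbital stability of an individual ring was known in three cases:

- Hill's vortex [C];
- Norbury rings close to Hill's vortex [CQZZ1];
- thin rings, for Norbury's $f$ [CQYZZ] and for $f=t_+^p$ with $p\ge2$ [CLQZZ].

Each proof uses uniqueness at or near an explicit limit. Elsewhere only *sets* of maximizers were known to be stable [C, CLQZZ], and [QZ] lists stability along the family as open. Protas [P] numerically reported a linear instability of fat rings, although the fattest rings are nonlinearly stable by [CQZZ1].

**Pairs.** Sets of maximizers are stable [BNL, AC], and concentrated patches are unique and stable [CQZZ2]. Abe and Choi [AC] studied the problem which, after scaling, reads
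$$\text{maximize } E(\zeta)-\tfrac12\|\zeta\|_{L^2}^2\ \text{ over }\ \{0\le\zeta\in X:\ I=\kappa,\ M\le1\}\qquad(\alpha=0). \tag{2}$$
Abe, Jeong, Qin and Zhan [AJQZ] proved that the maximizer is the Lamb dipole exactly for $\kappa\le\kappa_*=1.7622\ldots$. They proved uniqueness and stability for $\kappa$ near $\kappa_*$ and for large $\kappa$, and left the intermediate range open.

Related results are the quantitative stability of the Lamb dipole [LSZ], the nondegeneracy of a Sadovskii patch [DMW], and the finiteness of the set of maximizing patches in convex planar domains [CWW].

### New results

**Theorem 1.** *Let $\xi$ be a steady vortex of Morse index at most one. There are $\delta_0,C>0$ such that every admissible solution with $\delta=\|\zeta(0)-\xi\|_X\le\delta_0$ satisfies, for all $t\geq 0$,*
$$\inf_\tau\Big\{\int(1+w)|\zeta(t)-\xi_\tau|\,d\nu+\|\zeta(t)-\xi_\tau\|^2_{L^2(\nu)}+\|G(\zeta(t)-\xi_\tau)\|\Big\}\le C\sqrt\delta .$$

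**Theorem 2.** *Let $f$ grow at most polynomially. For all $W,\gamma>0$ a ground state exists, and every ground state has Morse index one. So does every steady vortex whose stream function maximizes $\int F(\varphi-Ww-\gamma)\,d\nu$ among $\varphi\in\mathcal H$ of the same norm (the Fraenkel–Berger principle).*

**Corollary.** *For all $\lambda,W,\gamma>0$, Norbury's problem has a least-action solution, and every such solution is orbitally stable.*

**Theorem 3.** *Let $f(t)=t_+^p$ with $p\ge1$. If $\alpha=0$, the ground state is unique up to translation for all $W,\gamma>0$. If $\alpha=1$, the same holds for each $W$ and all but countably many $\gamma$.*

**Theorem 4.** *For every $\kappa>0$, the maximizer of (2) is unique up to translation. For $\kappa>\kappa_*$ it is a ground state, and hence stable in the sense of Theorem 1.*

We do not prove that every solution on the Amick–Turner continuum has index one. Uniqueness and connectedness of the core in Norbury's problem at intermediate flux also remain open. Our stability proof needs neither.

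### Method

We use the lake setting, as in the paper of Dekeyser [D], which builds on work of Benjamin, Turkington and Burton. There a steady vortex is viewed as an energy maximizer among rearrangements for the depth-weighted measure. Second-order information then comes from symmetrized and dilated competitors and from convex relaxation.

In [D] the core shrinks to a point. For the depths $r^\alpha$, dilation acts exactly, so a dilation argument works for cores of any size. It shows that an index-one vortex is a constrained maximizer to second order. The new step excludes degeneracy: after a translation is removed, a neutral perturbation preserving circulation and impulse would have three nodal domains, whereas index one allows two.

This use of nodal domains is in the spirit of [Lin, FL]. Lemma 1 adapts an idea of Monneau and Weiss [MW], and Section 6 uses dilations as in [BL].

## 2. Preliminaries

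**Lifting** ([Ni, AF, AC]). Let $N=4+\alpha$. Regard $h=H/w$ as a function of $(Y,z)\in\mathbb R^{3+\alpha}\times\mathbb R$, with $r=|Y|$. Up to a constant factor, $H\mapsto h$ is an isometry of $\mathcal H$ onto the axisymmetric part of $\dot H^1(\mathbb R^N)$. The equation $LH=\zeta$ becomes
$$-\Delta h=(1+\alpha)r^{\alpha-1}\zeta. \tag{3}$$
If $H=G\sigma$, then $h$ is a constant multiple of the Newtonian potential of $w\sigma$, spread uniformly over the spheres $|Y|=r$. The kernel of $G$ is positive, logarithmically singular, and strictly decreasing in $|z-z'|$.

For a steady vortex it follows that $\psi\in W^{2,s}_{\rm loc}$ for all $s<\infty$, that $\nabla\psi$ is locally log-Lipschitz, and that $\psi_z\in\mathcal H$. Also, $\psi/w$ is bounded and tends to zero at infinity. Hence there are a compact rectangle $B\subset\Pi$ and $c_B>0$ with
$$\Psi\le-c_B(1+w)\quad\text{outside the interior of }B. \tag{4}$$

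**Estimates.** We have
$$\|G\zeta\|_\infty+\|G\zeta\|\le C\|\zeta\|_X. \tag{5}$$
The second bound follows from the first. For $\alpha=1$ the first is in [C, Lemmas 2.2–2.3]. For $\alpha=0$ it follows from
$$G(x,x')=\frac1{4\pi}\log\Big(1+\frac{4rr'}{|x-x'|^2}\Big)\le\frac1{2\pi}\Big(\log(1+2r')+\log_+\frac1{|x-x'|}\Big). \tag{6}$$

Hardy's inequality, together with Sobolev's inequality on a cover of bounded overlap by discs $B_x=B(x,r/2)$, gives
$$\int|r^{-\alpha/2}\varphi|^sr^{-2}dx\le C_s\|\varphi\|^s\qquad(2\le s<\infty). \tag{7}$$

We use *unique continuation* in the following form [HW]: a nonzero solution of $LH=VH$ on a connected open set, with $V$ locally bounded, vanishes only on a null set.

**Convexity.** Let $F^*$ be the convex conjugate of $F$, and put $\mathcal C(\zeta)=\int F^*(\zeta)\,d\nu$. We have $F^*(0)=0$, and $F^*$ is nondecreasing on $[0,\infty)$ and Lipschitz on each interval $[0,f(a)]$. Set
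$$\rho(a,k)=F(a+k)-F(a)-f(a)k\ge0,\qquad R(K)=\int\rho(\Psi,K)\,d\nu .$$
Then $S(\psi+H)-S(\psi)=\frac12\|H\|^2-R(H)$.

Subtracting the identity $\xi\Psi=F^*(\xi)+F(\Psi)$ from Young's inequality $\zeta(\Psi+K)\le F^*(\zeta)+F(\Psi+K)$ gives
$$\int(\zeta-\xi)(\Psi+K)\,d\nu\le\mathcal C(\zeta)-\mathcal C(\xi)+R(K). \tag{8}$$

## 3. The second variation

The increments of $S$ are additive over disjoint supports. Hence Morse index at most one implies:

**(★)** There are no nonnegative $H_1,H_2\in\mathrm{Lip}_c(\Pi)$ with disjoint supports such that $Q(H_1)<0$ and $Q(H_2)<0$.

In Sections 3–5 we assume only (★).

**Lemma 1.** *The set $\Gamma=\{\Psi=0\}$ is null. If $\lambda>0$, then $\nabla\Psi\neq0$ on $\Gamma$. Define*
$$d\mu=f'(\Psi)\mathbf 1_{\{\Psi>0\}}\,d\nu+\lambda r^\alpha|\nabla\Psi|^{-1}ds|_\Gamma ,$$
*omitting the last term if $\lambda=0$. If $|K|\le c_B(1+w)$ outside $B$ and $\|K\|_{W^{1,\infty}(B)}\to0$, then*
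$$R(K)=\tfrac12\int K^2d\mu+o\big(\|K\|_{H^1(B)}^2\big). \tag{9}$$

*Proof.* Write $f=\lambda\mathbf 1_{(0,\infty)}+f_1$, and correspondingly $\rho=\lambda\rho_0+\rho_1$ with $\rho_0,\rho_1\ge0$. Here $\rho_0(a,k)=|a+k|$ if exactly one of $a$ and $a+k$ is positive, and $\rho_0=0$ otherwise. Thus $\int\rho_0(a,k)\,da=k^2/2$.

*Step 1: regular curves.* Let $\Gamma'\subset\Gamma$ be a finite union of closed $C^1$ curves on which $\nabla\Psi\ne0$. A thin neighbourhood $O$ of $\Gamma'$ has $C^1$ coordinates $(y,a)$, with $y\in\Gamma'$ and $a=\Psi$. In these coordinates $d\nu=(1+o(1))r^\alpha|\nabla\Psi|^{-1}ds(y)\,da$ as $a\to0$. On each fibre, $a+K$ has slope $1+o(1)$. Integrating along the fibres gives
$$\int_O\rho_0(\Psi,K)\,d\nu=\big(\tfrac12+o(1)\big)\int_{\Gamma'}\frac{r^\alpha K^2}{|\nabla\Psi|}\,ds. \tag{10}$$

*Step 2: regularity.* If $\lambda=0$, then $L\Psi=V\Psi$ with $V$ bounded, so $\Gamma$ is null. Assume now that $\lambda>0$.

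No point $x_0\in\Pi$ can have the following property.

(†) There is $c_0>0$ such that every punctured disc about $x_0$ contains a compact set $\Sigma$ with $\liminf_{t\to0}2t^{-2}R(tH)\ge c_0$ for all $H\in\mathrm{Lip}_c(\Pi)$ equal to $1$ near $\Sigma$.

Indeed, points have zero capacity. So logarithmic cutoffs would give $H_1\ge0$, equal to $1$ near such a $\Sigma$ and to $0$ near $x_0$, with $\|H_1\|^2<c_0$. Then $Q(H_1)<0$. Repeating this inside a disc about $x_0$ where $H_1=0$ contradicts (★).

Call $x_0$ *singular* if $\Psi$ and $\nabla\Psi$ vanish at $x_0$, but $\Psi$ is not identically zero in any neighbourhood of $x_0$. Let $x_0$ be singular. Since $L\Psi\ge0$, the strong maximum principle shows that every small circle about $x_0$ meets $\{\Psi<0\}$. It also shows that every disc about $x_0$ meets $\{\Psi>0\}$, since otherwise $L\Psi=0$ and $\Psi\le0$ there.

Suppose that every small circle about $x_0$ meets $\{\Psi>0\}$. On the circle of radius $s$ we have $|\nabla\Psi|\le Cs\log(1/s)$. For small $|t|$, the integral of $\rho_0(\Psi,t)$ over this circle is therefore at least $t^2/(2Cs\log(1/s))$. Since $\int_0ds/(s\log(1/s))=\infty$, Fatou's lemma gives (†) with $\Sigma$ an annulus, which is impossible.

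Hence arbitrarily small circles about any singular point miss $\{\Psi>0\}$. In particular, the boundary of a component $A$ of $\{\Psi>0\}$ contains no singular point. So $\nabla\Psi\ne0$ on $\partial A$. The Cauchy–Schwarz and isoperimetric inequalities give
$$\int_{\partial A}\frac{r^\alpha\,ds}{|\nabla\Psi|}\ge\frac{|\partial A|^2}{\int_{\partial A}r^{-\alpha}|\nabla\Psi|\,ds}=\frac{|\partial A|^2}{\int_A\xi\,d\nu}\ge c>0,$$
uniformly in $A$. Each of the small circles above encloses such a component. By (10), property (†) holds with $\Sigma=\partial A$, a contradiction.

So there are no singular points. The interior of $\Gamma$ is then empty, because its boundary points would be singular. Thus $\nabla\Psi\ne0$ on $\Gamma$.

*Step 3: the expansion.* By (4), only $B$ contributes to $R(K)$. The $\rho_0$ term is handled by (10) and the trace inequality. For the other term,
$$\rho_1(\Psi,K)=K^2\int_0^1(1-s)f_1'(\Psi+sK)\,ds .$$
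Since $\Gamma$ is null, the integral tends to $\frac12f'(\Psi)\mathbf 1_{\{\Psi>0\}}$ in $L^2(B)$. The embedding $H^1(B)\subset L^4(B)$ completes the proof. ∎

Consequently $Q(H)=\|H\|^2-\int H^2d\mu$, and we extend $Q$ to $\mathcal H$ by this formula. The trace map $\iota:\mathcal H\to L^2(\mu)$ is compact, and $\iota^*k=G(k\mu)$.

Discs of radius $s$ have $\mu$-measure $O(s)$, so $G(k\mu)$ is continuous by Cauchy–Schwarz. By the lifting it tends to zero at the axis and at infinity, that is, it lies in $C_0(\Pi)$.

The chain rule holds in the sense of measures:
$$(\nabla\xi)\,\nu=(\nabla\Psi)\,\mu. \tag{11}$$
In particular, $\psi_z$ lies in $\ker Q:=\ker(1-\iota^*\iota)$.

## 4. Nodal domains

A nodal domain of $H\in\mathcal H\cap C_0(\Pi)$ is a component $D$ of $\{H\neq0\}$. The function $H\mathbf 1_D$ belongs to $\mathcal H$, as one sees by truncating at level $\varepsilon$.

**Lemma 2.**

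1. *The operator $\iota^*\iota$ has at most one eigenvalue greater than $1$, counted with multiplicity.*
2. *An element of $\ker Q$ that vanishes on a nonempty open set is zero.*
3. *If $H\in\mathcal H\cap C_0(\Pi)$ has at least three nodal domains, then at most one of them satisfies $Q(H\mathbf 1_D)\le0$.*

*Proof.* (1) Suppose there are two orthogonal eigenfunctions with eigenvalues greater than $1$. They are also orthogonal in $L^2(\mu)$. A nonnegative one would be strictly positive, because $G$ is. So one of them, $H$, changes sign. Testing its equation with $H_\pm$ gives $Q(H_\pm)<0$. For small $\varepsilon$, mollifications of $(\pm H-\varepsilon)_+$ contradict (★).

(2) If $\lambda=0$, this is unique continuation. If $\lambda>0$, unique continuation applies off $\Gamma$. If $H$ vanishes on one side of an arc of $\Gamma$, it vanishes on the arc. The singular part of $H\mu$ then vanishes there, so unique continuation applies across the arc.

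(3) Suppose that $D_1$ and $D_2$ both satisfy the inequality. Some nontrivial combination of $H\mathbf 1_{D_1}$ and $H\mathbf 1_{D_2}$ is orthogonal to a top eigenfunction of $\iota^*\iota$. It has $Q\le0$, so by (1) it lies in $\ker Q$. It vanishes on a third nodal domain, which contradicts (2). ∎

The next lemma does not involve the vortex.

**Lemma 3.** *Let $\sigma$ be a signed measure with compact support in $\Pi$, and suppose $H=G\sigma$ is continuous. Put $h=H/w$ and $U(z)=h(0,z)$. Then $H$ has at least three nodal domains in each of the following cases.*

*(a) $H$ is not identically zero near infinity, and $\int d\sigma=\int w\,d\sigma=\int zw\,d\sigma=0$.*

*(b) $U$ has alternating signs at four points.*

*Proof.* The map $x\mapsto x/(1+|x|)$ identifies $\Pi$ with a half-disc. Call a boundary point positive (negative) if it is the endpoint of an arc in $\Pi$ on which $H>0$ ($H<0$).

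It suffices to find four boundary points whose signs alternate in cyclic order. For if $\{H>0\}$ and $\{H<0\}$ were both connected, we would get two disjoint crosscuts with interlaced endpoints, contrary to the Jordan curve theorem. This proves (b).

For (a), expand the harmonic function $h$ near infinity:
$$h=\sum_{l\ge0}a_l|x|^{2-N-l}C_l(z/|x|).$$
Here $C_l$ is the Gegenbauer polynomial of degree $l$ and parameter $(N-2)/2$. It has $l$ simple zeros in $(-1,1)$ and does not vanish at $\pm1$.

The coefficients $a_0$ and $a_1$ are multiples of $\int w\,d\sigma$ and $\int zw\,d\sigma$. So the first nonzero term has $l\ge2$. Hence $U\not\equiv0$. Also, after possibly replacing $H$ by $-H$, there are three successive rays in $\Pi$ along which $H$ eventually has the signs $+,-,+$.

On the axis,
$$U(z)=c\int\frac{r'^{\,1+\alpha}\,d\sigma(r',z')}{(r'^2+(z-z')^2)^{(2+\alpha)/2}},\qquad\text{so}\qquad\int U\,dz=c'\int d\sigma=0 .$$
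Thus $U$ is negative somewhere. This supplies the fourth point. ∎

**Proposition 4.** *If $H\in\ker Q$ and $\int H\,d\mu=\int wH\,d\mu=0$, then $H$ is a multiple of $\psi_z$.*

*Proof.* By (11), $\psi_z$ satisfies the same two conditions, and $\int zw\psi_z\,d\mu=-I(\xi)\ne0$. Subtracting a multiple of $\psi_z$, we may assume that also $\int zwH\,d\mu=0$.

If $H\ne0$, then Lemmas 2(2) and 3(a) show that $H=G(H\mu)$ has at least three nodal domains. Testing the equation gives $Q(H\mathbf 1_D)=0$ for each of them. This contradicts Lemma 2(3). ∎

## 5. Coercivity and stability

Let $\mathcal Z=\operatorname{span}\{1,w,\Psi\}$.

**Proposition 5.** *The Morse index is exactly one. There is $\theta>0$ such that*
$$\min_{\ell\in\mathcal Z}\int(H-\ell)^2d\mu\le(1-\theta)\|H\|^2\qquad\text{whenever }\langle H,\psi_z\rangle=0 .$$

*Proof.* Let $T=\iota\iota^*$, and let $q(k)=\langle(1-T)k,k\rangle_{L^2(\mu)}$. By Lemma 2(1), $q$ has index at most one.

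The dilation $\xi^t=\xi(\cdot/t)$ satisfies $G\xi^t=t^{2+2\alpha}\psi(\cdot/t)$. Differentiate at $t=1$ and use (11). With $k_0=x\cdot\nabla\Psi$, we get $Tk_0=x\cdot\nabla\psi-(2+2\alpha)\psi$. Therefore
$$(1-T)k_0=(1+\alpha)g,\qquad g=2\Psi+Ww+2\gamma\in\mathcal Z .$$
Using $\int\xi\,x\cdot\nabla\Psi\,d\nu=-(2+\alpha)\int F(\Psi)\,d\nu$, we find
$$\int gk_0\,d\mu=-\int\xi\big((2+\alpha)g+x\cdot\nabla g\big)d\nu=-2(2+\alpha)(\mathcal C+\gamma M)-(3+2\alpha)WI<0 .$$
So $q(k_0)<0$, and the index is one.

It follows that $q\ge0$ on the $q$-orthogonal complement of $k_0$, which is $g^\perp\supset\mathcal Z^\perp$. Suppose $k\in\mathcal Z^\perp$ and $q(k)=0$. Then $q(k,\cdot)$ vanishes on $g^\perp$, by Cauchy–Schwarz, and it vanishes on $k_0$. So $Tk=k$. Proposition 4, applied to $\iota^*k$, gives $k\in\mathbb R\,\iota\psi_z$.

Conversely $\iota\psi_z\in\mathcal Z^\perp$, since also $\int\Psi\psi_z\,d\mu=-\int\partial_zF(\Psi)\,d\nu=0$.

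Let $P$ be the orthogonal projection onto $\mathcal Z^\perp$. We have shown that $PTP\le1$, with $1$ a simple eigenvalue. The compact operator $\iota^*P\iota$ has the same nonzero spectrum, with multiplicities, and it fixes $\psi_z$. Its norm on $\psi_z^\perp$ is therefore less than $1$, which is the claim. ∎

Let $m=\|\xi\|_\infty$. For $\zeta\in X$ with $0\le\zeta\le m$, write $\Delta E=E(\zeta)-E(\xi)$, and similarly for $\mathcal C,I,M$. Put
$$\mathcal D(\zeta)=(-\Delta E)_++(\Delta\mathcal C)_++(\Delta I)_++(\Delta M)_+,\qquad d(\zeta)=\inf_\tau\|G(\zeta-\xi_\tau)\| .$$

**Proposition 6.** *There are $\eta,C>0$ such that, if $d(\zeta)\le\eta$ and $\mathcal D(\zeta)\le\eta$, then for some $\tau$*
$$\|G(\zeta-\xi_\tau)\|+\int(1+w)|\zeta-\xi_\tau|\,d\nu\le C\sqrt{\mathcal D(\zeta)} .$$

In particular, up to translation, $\xi$ is a strict local energy maximizer among its rearrangements with the same impulse.

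*Proof.* For $\eta<\|\psi\|$ the infimum defining $d$ is attained. Translate $\zeta$ so that it is attained at $\tau=0$. Then $H=G(\zeta-\xi)$ is orthogonal to $\psi_z$.

By (3), the mean value formula on balls of radius $s$, and Sobolev's inequality,
$$\|H/w\|_\infty\le Cs^{1-N/2}\|H\|+Cs^{1+\alpha}\qquad(s>0).$$
So $\|H/w\|_\infty\to0$ as $\eta\to0$, uniformly in $\zeta$. Since $|LH|\le m$, interior estimates and interpolation give $\|H\|_{C^1(B)}\to0$.

Choose a minimizer $\ell=a+bw+c\Psi$ in Proposition 5 with $|a|+|b|+|c|\le C\|H\|$. Put $K=(H-\ell)/(1+c)$. Then (9) applies and gives
$$(1+c)R(K)\le\tfrac12(1-\theta+o(1))\|H\|^2 .$$
We also have
$$(1+c)(\Psi+K)=G\zeta-(W+b)w-(\gamma+a),\qquad\int(\zeta-\xi)G\zeta\,d\nu=\Delta E+\tfrac12\|H\|^2 .$$
Multiplying (8) by $1+c$ therefore yields
$$\tfrac12(\theta-o(1))\|H\|^2\le-\Delta E+(1+c)\Delta\mathcal C+(W+b)\Delta I+(\gamma+a)\Delta M .$$
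The coefficients $1+c$, $W+b$, $\gamma+a$ are positive for small $\eta$. Hence $\|H\|^2\le C\mathcal D$.

Next apply (8) with $K=\varepsilon(1+w)\operatorname{sign}(\zeta-\xi)$. For small $\varepsilon>0$, (9) gives
$$R(K)\le R(\varepsilon(1+w))+R(-\varepsilon(1+w))\le C\varepsilon^2 .$$
Thus
$$\varepsilon\int(1+w)|\zeta-\xi|\,d\nu\le\Delta\mathcal C+W\Delta I+\gamma\Delta M-\Delta E+\tfrac12\|H\|^2+C\varepsilon^2\le C(\mathcal D+\varepsilon^2).$$
Divide by $\varepsilon$ and let $\varepsilon\downarrow\sqrt{\mathcal D}$. ∎

**Proof of Theorem 1.** Split $\zeta=\bar\zeta+\zeta'$, where $\bar\zeta=\min(\zeta,m)$. By equimeasurability, at all times
$$\|\zeta'\|_{L^1(\nu)}+\|\zeta'\|_{L^2(\nu)}\le\delta,\qquad\mathcal C(\bar\zeta)\le\mathcal C(\xi)+C\delta .$$
Since $\bar\zeta\le\zeta$, we have $I(\bar\zeta)\le I(\xi)+\delta$ and $M(\bar\zeta)\le M(\xi)+\delta$. By (5) and the conservation laws,
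$$E(\bar\zeta)\ge E(\zeta)-\int\zeta'\,G\zeta\,d\nu\ge E(\xi)-C\delta .$$
So $\mathcal D(\bar\zeta(t))\le C\delta$ for all $t$.

The function $d(\bar\zeta(t))$ is continuous by (5), and initially it is $O(\delta)$. By Proposition 6 it is at most $C\sqrt\delta$ whenever it is at most $\eta$. For small $\delta$ it therefore never reaches $\eta$, and Proposition 6 applies at all times.

This proves the estimate for $\bar\zeta$; the $L^2$ term is controlled because $|\bar\zeta-\xi_\tau|\le m$. Finally, $I(\zeta')=I(\zeta(0))-I(\bar\zeta)\le C\sqrt\delta$. So $\|\zeta'\|_X\le C\sqrt\delta$, and the estimate for $\zeta$ follows from (5). ∎

## 6. Ground states: proof of Theorem 2

Put
$$\mathcal A=\mathcal C+\gamma M,\qquad J=\mathcal A+WI-E,\qquad n=2\mathcal A+WI,\qquad\beta=\frac{1+\alpha}{4+3\alpha}.$$
We work with nonzero $\zeta\ge0$ such that $n(\zeta)<\infty$. By the growth assumption, $F^*(s)+\gamma s\ge c(s+s^q)$ for $s\geq0$, with some $q\in(1,3/2)$.

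*Step 1: a dilation problem.* Fix a large $s>2$, with conjugate exponent $s'$. For small $|\varepsilon|$, the point $\big(s',(\frac{3\alpha}2+\frac2s+\varepsilon)s'\big)$ lies inside the triangle with vertices $(1,\alpha)$, $(1,1+2\alpha)$ and $(q,\alpha)$. The weighted arithmetic–geometric mean inequality gives
$$\int\big(r^{3\alpha/2+2/s+\varepsilon}\zeta\big)^{s'}dx\le Cn(\zeta). \tag{12}$$
With (7) and Hölder's inequality, this yields $E\le Cn^{2/s'}$.

For $\zeta^t=\zeta(\cdot/t)$ we have
$$J(\zeta^t)=t^{2+\alpha}\mathcal A+t^{3+2\alpha}WI-t^{4+3\alpha}E .$$
This function of $t>0$ has exactly one critical point, a nondegenerate maximum. Its derivative at $t=1$ is $(4+3\alpha)(J-\beta n)$. Call $\zeta$ *normalized* if $J=\beta n$, and set
$$S_0=\inf_\zeta\max_tJ(\zeta^t)=\inf\{\beta n(\zeta):\zeta\text{ normalized}\}.$$
A normalized $\zeta$ satisfies $cn\le E\le Cn^{2/s'}$, and $2/s'>1$. So $n$ and $E$ are bounded away from zero on normalized functions.

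*Step 2: the infimum is attained.* Steiner symmetrization in $z$ preserves $\mathcal A$ and $I$. By Riesz's inequality it does not decrease $E$. Take a normalized, Steiner symmetric minimizing sequence $\zeta_j$. Along a subsequence, $\zeta_j\rightharpoonup\xi$ in $L^q(\nu)$ and $\psi_j=G\zeta_j\rightharpoonup G\xi$ in $\mathcal H$.

We split $\int\zeta_j\psi_j\,d\nu$ into three parts.

- The region $r\notin[1/\Lambda,\Lambda]$ contributes $O(\Lambda^{-|\varepsilon|})$, by (7) and (12).
- For $r\in[1/\Lambda,\Lambda]$, the function $\psi_j(r,\cdot)$ is symmetric decreasing and bounded in $L^2(\mathbb R)$, by the trace inequality. So $\psi_j\le C_\Lambda|z|^{-1/2}$, and the contribution of large $|z|$ is uniformly small.
- On the remaining rectangle, Rellich's theorem gives convergence.

Hence $E(\zeta_j)\to E(\xi)>0$. Since $\mathcal A$ and $I$ are weakly lower semicontinuous, $J(\xi^t)\le S_0$ for all $t$. After a dilation, $\xi$ is a normalized minimizer.

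*Step 3: the minimizer is a steady vortex.* The quantity $\max_tJ(\zeta^t)$ is a smooth function of $(\mathcal A,WI,E)$. Its gradient at a normalized point is $(1,1,-1)$. Vary along $\xi+\varepsilon(\zeta-\xi)$ and use the convexity of $\mathcal A$. This shows that $\xi$ minimizes
$$\zeta\mapsto\int\big(F^*(\zeta)-\Psi\zeta\big)\,d\nu. \tag{13}$$
So $\xi\in\partial F(\Psi)$ almost everywhere.

By polynomial growth and (7), $\Psi\in W^{2,s}_{\rm loc}$ for all finite $s$. Hence $\xi=L\Psi=0$ almost everywhere on $\{\Psi=0\}$, and $\xi=f(\Psi)$.

The scaled interior estimate on $B_x$ reads
$$\psi(x)\le Cr^{\alpha/2}\|r^{-1-\alpha/2}\psi\|_{L^2(B_x)}+Cr^{2+2\alpha-(2+\alpha)/q}\|\xi\|_{L^q(B_x,\nu)} .$$
Both exponents of $r$ in front of the norms lie in $[0,1+\alpha]$. Both norms tend to zero as $x$ leaves the compact subsets of $\Pi$. Thus $\psi=o(1+w)$, and $\xi$ is compactly supported and bounded.

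*Step 4: ground states are exactly the normalized minimizers.* Every steady vortex satisfies $S(\psi)=J(\xi)$ and minimizes (13). The $C^1$ function $b(t)=\int\xi^t\psi\,d\nu$ satisfies $b(t)=t^{4+3\alpha}b(1/t)$, so $b'(1)=(4+3\alpha)E$. Differentiating (13) along $\xi^t$ now shows that $\xi$ is normalized. With Steps 2 and 3, this proves the claim and the existence of ground states.

*Step 5: ground states satisfy (★).* Let $\xi$ be a ground state. We first show that
$$n(\zeta)=n(\xi)\ \Longrightarrow\ J(\zeta)\ge S_0. \tag{14}$$
Otherwise $J(\zeta)<\beta n(\zeta)$, so $\zeta^t$ is normalized for some $t<1$. Then $S_0\le\beta n(\zeta^t)<\beta n(\xi)=S_0$, which is absurd.

Suppose that $H_1,H_2$ violate (★). Put $K_s=\varepsilon(sH_1-(1-s)H_2)$. For small $\varepsilon>0$ we have $S(\psi+K_s)<S_0$ for all $s\in[0,1]$.

The functions $f(\Psi+K_s)$ increase with $s$. They are at most $\xi$ at $s=0$ and at least $\xi$ at $s=1$. Hence there are $s$ and $\zeta\in\partial F(\Psi+K_s)$ with $n(\zeta)=n(\xi)$; at a jump, take a convex combination of the one-sided limits. But then
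$$J(\zeta)=\int\zeta(\psi+K_s)\,d\nu-E(\zeta)-\int F(\Psi+K_s)\,d\nu\le S(\psi+K_s)<S_0,$$
contradicting (14). So (★) holds, and the index is one by Proposition 5.

*Step 6: Fraenkel–Berger maximizers.* Suppose that $H_1,H_2$ violate (★). Then $\langle\psi,H_1\rangle=\int\xi H_1\,d\nu>0$, since otherwise $R(tH_1)=0$ for $t<0$. So the span of $H_1,H_2$ contains arbitrarily small $H\ne0$ with $\|\psi+H\|=\|\psi\|$. These satisfy $S(\psi+H)<S(\psi)$, which contradicts maximality. ∎

## 7. Uniqueness

### Proof of Theorem 3

Let $\xi_1,\xi_2$ be ground states with the same $W$ and $\gamma$. Write $I_i=I(\xi_i)$ and $M_i=M(\xi_i)$.

*Step 1: $H=\psi_1-\psi_2$ has at most two nodal domains.* Otherwise two of its nodal domains have the same sign, which we may take to be positive by exchanging the indices. On such a domain $D$, the convexity of $f$ gives
$$\|H\mathbf 1_D\|^2=\int_D\big(f(\Psi_1)-f(\Psi_2)\big)H\,d\nu\le\int_Df'(\Psi_1)H^2d\nu .$$
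This contradicts Lemma 2(3) for $\xi_1$. The same conclusion holds after any translation of $\xi_2$.

*Step 2: it suffices to prove $M_1=M_2$.* For $f=t_+^p$ we have $2E=(1+1/p)\mathcal C+WI+\gamma M$. Combining this with $S_0=J=\beta n$ gives
$$(p+1)WI_i+2\gamma M_i=\big(4p-(p-1)/\beta\big)S_0. \tag{15}$$
So $M_1=M_2$ implies $I_1=I_2$. In that case, translate $\xi_2$ so that $\int zw(\xi_1-\xi_2)\,d\nu=0$. By Step 1 and Lemma 3(a), $H$ vanishes near infinity. Since $LH=VH$ with $V$ bounded, $H\equiv0$.

*Step 3: rings.* Regard $S_0$ as a function of the flux. It lies below the two smooth functions $\max_tJ(\xi_i^t)$, which touch it at $\gamma$ with slopes $M_i$. If $M_1<M_2$, the upper right Dini derivative of $S_0$ at $\gamma$ is smaller than its lower left Dini derivative. For any real function this happens at only countably many points.

*Step 4: pairs.* Let $\alpha=0$, and suppose that $M_1<M_2$. By (15), $I_1>I_2$.

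Steiner symmetrization cannot increase the energy of a minimizer. By the equality case of Riesz's inequality for strictly decreasing kernels [LL, Theorem 3.9], we may translate both $\xi_i$ to be Steiner symmetric about $z=0$. The axis velocities
$$U_i(z)=\partial_r\psi_i(0,z)=\frac1\pi\int\frac{r'\xi_i(r',z')}{r'^2+(z-z')^2}\,dr'dz'$$
are then even and strictly decreasing in $|z|$. They satisfy $\int U_i\,dz=M_i$ and $z^2U_i\to I_i/\pi$ as $|z|\to\infty$.

Multiplying $-\Delta\psi_i=\xi_i$ by $\partial_r\psi_i=\partial_r\Psi_i+W$ and integrating gives
$$\int U_i^2\,dz=2W\int U_i\,dz. \tag{16}$$
In particular $t_i:=U_i(0)>2W$ (compare [CJS]).

For every $\tau$, the function $V_\tau=U_1-U_2(\cdot-\tau)$ is positive for large $|z|$. By Step 1 and Lemma 3(b),
$$V_\tau\text{ never takes the signs }-,+,-\text{ at three increasing points.} \tag{17}$$
The function $V_0$ is even and has negative integral, so (17) forces $t_1\le t_2$.

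Define $Z_i(t)\ge0$ by $U_i(Z_i(t))=t$ for $0<t\le t_i$, and put $Z_i(t)=0$ for $t>t_i$. We claim that $Z=Z_1-Z_2$ is nonincreasing on $(0,t_1)$.

If not, choose $0<t'<t''<t_1$ and $\tau\ne0$ with $Z(t')<\tau<Z(t'')$. Put $a=Z_1(t'')$ and $b=Z_1(t')$. Then $\tau<a<b$, and:

- $V_\tau(\tau)=U_1(\tau)-t_2<0$;
- $V_\tau(a)>0$, because $a-\tau>Z_2(t'')$;
- $V_\tau(b)<0$, because $0<b-\tau<Z_2(t')$.

This contradicts (17) and proves the claim.

Since also $Z\le0$ on $(t_1,\infty)$, we obtain $\int_0^\infty(t-t_1/2)Z\,dt\le0$. By the layer-cake formula, (16) says that $\int_0^\infty(t-W)Z_i\,dt=0$. Subtracting,
$$0\le\Big(\frac{t_1}2-W\Big)\int_0^\infty Z\,dt=\Big(\frac{t_1}2-W\Big)\frac{M_1-M_2}2<0 .$$
This contradiction completes the proof. ∎

### Proof of Theorem 4

Here $\alpha=0$, $f=t_+$ and $\mathcal C=\frac12\|\zeta\|_{L^2}^2$. We use three facts from [AJQZ, Theorems 1.1 and 1.2] about (2) with a general mass bound $M\le M_0$:

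- maximizers exist;
- if $\kappa/M_0\le\kappa_*$, they are the translates of $\kappa$ times a fixed Lamb dipole;
- if $\kappa/M_0>\kappa_*$, they have $M=M_0$.

Write the maximum in (2) as $e(\kappa)^2$. Translation away from the axis increases $E$ without bound, by (6). Thus $e$ is positive, nondecreasing and unbounded. Multiplying $\zeta$ by constants less than $1$ shows that $e(\kappa)/\kappa$ is nonincreasing. Since $e$ is linear near $0$, it is continuous on $[0,\infty)$ with $e(0)=0$. Moreover, (6) gives $E\le C(\sqrt\kappa+\|\zeta\|_{L^2})$ on the constraint set, so $e(\kappa)=o(\kappa)$ at infinity.

Fix $\kappa>\kappa_*$. Let $s\mapsto Ws+\gamma$ be a supporting line at $\kappa$ of the concave envelope of $e$. Then $W>0$ and $\gamma\ge0$. The line touches $e$ at points $\kappa_1\le\kappa\le\kappa_2$, since otherwise a small tilt would give a majorant that is lower at $\kappa$. By homogeneity,
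$$E-\mathcal C\le(WI+\gamma M)^2\qquad\text{for all }0\le\zeta\in X. \tag{18}$$

If $\gamma=0$, then by (18) a maximizer at $\kappa_2$ remains a maximizer for $M_0$ slightly greater than $1$. This contradicts the third fact. So $\gamma>0$, and hence $\kappa_1>0$.

Any maximizer at a contact point gives equality in (18) and has $M=1$. Let $\xi$ be its multiple with $WI+\gamma M=\frac12$. The first variation of (18) gives
$$\xi=(G\xi-Wr-\gamma)_+ .$$
As in Step 3 of Section 6, $\xi$ is a steady vortex.

Every steady vortex with these parameters satisfies $S=E-\mathcal C=\frac12(WI+\gamma M)$. So (18) gives $S\ge\frac14$, with equality for $\xi$. Hence $\xi$ is a ground state.

By Theorem 3, $\xi$ is unique up to translation. In particular the ratio $I/M$ is determined, so $\kappa_1=\kappa=\kappa_2$. Thus every maximizer at $\kappa$ is a translate of $\xi/M(\xi)$. By homogeneity this is a ground state for the parameters $(W,\gamma)/M(\xi)$, and Theorems 1 and 2 apply. ∎
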